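\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin={3cm,3cm},hmargin={2.3cm,2.3cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dgr}{\mathrm{d}^{\mathrm{gr}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{\textsc{A short proof of the scaling limit\\ of planar maps with large faces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
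\maketitle

\begin{abstract}
We give a short proof of the theorem of Curien, Miermont and Riera that non-generic Boltzmann planar maps of index $\alpha\in(1,2)$ converge, after rescaling, to the $\alpha$-stable carpet or gasket. The key estimate is that the faces touching a typical geodesic hide all of it from any third point, except for a set of dimension less than one. We prove this on the discrete maps, with the ordinary one-source mobile coding. We need no information on the topology of the limit, nor on the uniqueness of its geodesics.
\end{abstract}

\section{Introduction}

Large random planar maps with small faces are described by the \textit{Brownian sphere}, as was shown by Le Gall \cite{LG13} and Miermont \cite{Mie13}. When the face degrees have heavy tails, some faces stay visible at the macroscopic scale and other spaces appear. Le Gall \& Miermont \cite{LGM11} found the right normalization in this regime and proved convergence along subsequences, see also Marzouk \cite{Mar18}. Uniqueness of the limit was established by Curien, Miermont \& Riera \cite{CMR25}, at the end of a long study of its topology and of its geodesics. To our knowledge theirs has remained the only proof. The aim of this work is to give a much shorter one.

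\paragraph{Non-generic Boltzmann maps.}
All our planar maps are finite, rooted and bipartite. A sequence $\bq=(q_k)_{k\geq1}$ of non-negative numbers gives to a map the weight $\prod_f q_{\deg(f)/2}$, the product being over its faces. Put
$$g_\bq(x):=1+\sum_{k\geq1}\binom{2k-1}{k-1}q_kx^k,\qquad z:=\inf\{x>0:g_\bq(x)=x\}.$$
The sequence $\bq$ is admissible, critical and \textbf{non-generic with exponent} $\alpha\in(1,2)$ if $z<\infty$ and, for some constant $\fs=\fs_\bq>0$,
\begin{equation}\label{eq:nongeneric}
g_\bq(zx)=zx+\fs\Big(\frac{1-x}{2}\Big)^{\alpha}(1+o(1)),\qquad x\uparrow1 .
\end{equation}
Equivalently, the pointed maps whose root face has degree larger than $k$ have total weight asymptotic to $2\fs k^{-\alpha}/|\Gamma(1-\alpha)|$, see \cite[Chapter 5]{Cur23}. Let $\mathfrak{M}_n$ be a map with $n$ vertices chosen proportionally to its weight, $n$ being restricted to values for which this makes sense. Its vertex set carries the graph distance $\dgr$ and the uniform probability measure $\mathrm{vol}$.

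\begin{theo}[Curien--Miermont--Riera]\label{thm:main}
Let $\alpha\in(1,2)$. For every admissible, critical and non-generic sequence $\bq$ with exponent $\alpha$,
$$\Big(V(\mathfrak{M}_n),\,(\fs n)^{-\frac1{2\alpha}}\dgr,\,\mathrm{vol}\Big)\xrightarrow[n\to\infty]{(d)}\big(\mathcal{S}_\alpha,D^*,\mathrm{Vol}\big)$$
in the Gromov--Hausdorff--Prokhorov sense. The limit is the compact metric measure space defined below. Its law depends only on $\alpha$, and its Hausdorff dimension is almost surely $2\alpha$.
\end{theo}

\paragraph{The limit space.}
Let $X$ be the excursion of length $1$ of the spectrally positive stable process with Laplace exponent $\lambda^\alpha$, with $X_{0-}=0$. Attach an independent standard Brownian bridge $\mathrm{b}_s$ to each time $s$ at which $\Delta_s:=X_s-X_{s-}>0$. The \textbf{label process} is
$$Z_t:=\sum_{s\leq t}\sqrt{\Delta_s}\ \mathrm{b}_s\Big(\Delta_s^{-1}\big(\inf\nolimits_{[s,t]}X-X_{s-}\big)_+\Big),\qquad t\in[0,1].$$
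By \cite{LGM11}, this series defines a process with a modification that is H\"older continuous of every order less than $\frac1{2\alpha}$. For $s<t$, we write $s\sim t$ and $t\sim s$ when $X_{s-}=X_t=\inf_{[s,t]}X$, and we always have $s\sim s$. For $s\leq t$ put
\begin{equation}\label{eq:z}
\fz(s,t)=\fz(t,s):=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[0,s]\cup[t,1]}Z\Big),
\end{equation}
and finally
\begin{equation}\label{eq:Dstar}
D^*(s,t):=\inf\Big\{\sum_{h=1}^p\fz(s_h,t_h)\ :\ p\geq1,\ s_1=s,\ t_p=t,\ t_h\sim s_{h+1}\text{ for }h<p\Big\}.
\end{equation}
This is a continuous pseudo-distance. The space $\mathcal{S}_\alpha$ is the quotient of $[0,1]$ by $\{D^*=0\}$, and $\mathrm{Vol}$ is the image of Lebesgue measure. It is named the $\alpha$-stable carpet for $\alpha\geq3/2$ and the $\alpha$-stable gasket for $\alpha<3/2$.

\medskip
We now go through the steps of the proof, and say for each one what is borrowed and what is changed.

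\paragraph{1. Reduction to one model.}
The Bouttier--Di Francesco--Guitter (BDG) bijection codes a map with a distinguished vertex $v_*$ by a labeled tree. It yields subsequential limits $D\leq D^*$, and the task is to prove $D\geq D^*$. In other words, two typical points should be joined, at almost no extra cost, by a bounded number of pieces of geodesics aimed at $v_*$. By Le Gall's re-rooting trick \cite{LG13}, also used in \cite{CMR25}, it is enough to do this for a single weight sequence. We take the one of Ambj\o rn, Budd \& Makeenko \cite{ABM16}, and we let the number of vertices vary between $n$ and $2n$. The first choice makes the two-point function explicit, thanks to the continued fractions of Bouttier \& Guitter \cite{BG12}. The second lets us compute under the unconditioned Boltzmann law.

\paragraph{2. Faces shield geodesics.}
Let $\gamma$ be a geodesic between two typical points. If a face touches $\gamma$ twice on the same side, it encloses a \textit{pocket}, and a path from outside can only enter the pocket through $\gamma$. The idea of trapping geodesics between faces is due to \cite{CMR25}. There it is carried out around a typical point of $\gamma$, with a two-source bijection, its scaling limit, and stable processes conditioned to stay positive. We instead take for $\gamma$ the geodesic that can be read off the coding based at one of its own endpoints, as in \cite{LG13}, and we treat its two sides separately. A martingale argument shows that pockets occur with uniformly positive probability at every place and scale. The part of $\gamma$ that they leave uncovered is thus mean porous, in the spirit of Koskela \& Rohde \cite{KR97}, and has dimension less than one.

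\paragraph{3. Surgery in the discrete.}
Away from the uncovered part, $\gamma$ can be replaced by pieces of geodesics aimed at $v_*$. The remaining gaps are bridged with a bound on the volume of balls. This is the scheme of \cite{LG13,Mie13,CMR25}. In these works the bridging is done in the limit, and rests on the theorem that $D$ and $D^*$ have the same zeros. We do it before taking the limit, where a path is automatically a chain of the required kind and only needs to be shortened. The identification of the zeros of $D$, the fine study of the minima of $Z$, and the uniqueness and classification of geodesics are then not needed.

\paragraph{Structure of the paper and tools used.}
Section \ref{sec:BDG} recalls the coding and builds the subsequential limits. Section \ref{sec:conditional} deduces Theorem \ref{thm:main} from two estimates, which are proved in Sections \ref{sec:volume} and \ref{sec:pockets}. We rely on the BDG bijection, the invariance principle for its labeled trees, three path properties of $X$, and two continued fraction expansions. The value of the dimension was already known for all subsequential limits \cite{LGM11,Mar18}. No result of \cite{CMR25} is used. Conversely, we do not recover the other theorems of that paper, such as the homeomorphism with the Sierpinski carpet.

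The letters $c,C$ denote positive constants that may change from line to line, and $a\asymp b$ means $cb\leq a\leq Cb$.

\section{The BDG bijection and subsequential scaling limits}\label{sec:BDG}

\subsection{Mobiles and maps}

A \textbf{mobile} is a plane tree, white at even generations and black at odd ones, whose white vertices carry integer labels. The root has label $0$, and the label drops by at most $1$ from one neighbor of a black vertex to the next in clockwise order. Let $N$ be the number of white vertices and $\zeta$ the number of edges. We number the white corners $0,1,\dots,\zeta$ in contour order, the root corner being both $0$ and $\zeta$. Let $x_i$ be the vertex of corner $i$ and $L_i$ its label. If the contour leaves corner $i$ towards a black child, let $k_i$ be the degree of this child. Otherwise $i$ is the \textbf{last corner} of $x_i$, and we put $k_i=0$. The \L ukasiewicz path $W_i:=\sum_{j<i}(k_j-1)$ satisfies, for $i\leq j$,
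\begin{equation}\label{eq:same}
x_i=x_j\quad\Longleftrightarrow\quad W_i=W_j=\min_{[i,j]}W .
\end{equation}

The \textbf{successor} of a corner $i<\zeta$ is the next corner in cyclic order with label $L_i-1$, or an extra vertex $v_*$ if $L_i=\min L$. The arcs from the corners to their successors form a bipartite map $\fm$ with $N+1$ vertices, pointed at $v_*$ and rooted at the arc from corner $0$. Up to the orientation of the root, this is a bijection \cite{BDG04}. Black vertices of degree $k$ correspond to faces of degree $2k$, and
\begin{equation}\label{eq:dist}
\dgr(x_i,v_*)=L_i-\min L+1 .
\end{equation}
The iterated successors of a corner thus form a geodesic to $v_*$, called a \textbf{simple geodesic}. Every edge, directed towards $v_*$, is the first edge of a simple geodesic. Let $\fz_L$ be the pseudo-distance on corners given by \eqref{eq:z} with $L$ in place of $Z$. Then $\fz_L(i,j)=L_i-L_j$ when $j$ is an iterated successor of $i$, and following two simple geodesics until they merge gives
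\begin{equation}\label{eq:schaeffer}
\dgr(x_i,x_j)\leq\fz_L(i,j)+2 .
\end{equation}

A \textbf{chain} from $x$ to $y$ is a sequence of pairs of corners $(i_1,j_1),\dots,(i_p,j_p)$ with $x_{i_1}=x$, $x_{j_p}=y$ and $x_{j_h}=x_{i_{h+1}}$ for $h<p$. Its \textbf{cost} is $\sum_h\fz_L(i_h,j_h)$. We write $\mathrm{d}_K(x,y)$ for the least cost of a chain with at most $K$ pairs, with $\mathrm{d}_K(x,y)=\infty$ if $x$ or $y$ is $v_*$.

\paragraph{Boltzmann mobiles.}
Let $\mu$ be the law with generating function $g_\bq(zx)/z$. Under $\bP$, the $k_i$ are i.i.d.\ with law $\mu$ until $W$ hits $-1$, and the labeling is uniform given the tree. If the root is oriented by a fair coin, then $(\fm,v_*)$ is a pointed map chosen proportionally to its weight \cite{MM07,JS15}. Under any conditioning on $N$, the law of $\fm$ is therefore invariant under re-rooting at a uniform oriented edge, and $v_*$ is a uniform vertex given $\fm$. Given $N=n-1$, the map $\fm$ has the law of $\mathfrak{M}_n$.

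\subsection{Scaling limits of mobiles}

The following invariance principle is due to Kortchemski \cite{Kor12} for the tree and to Marzouk \cite{Mar18} for the labels, extending \cite{LGM11}. These authors work with the tree coded by $W$, whose leaves are our last corners.

\begin{theo}[\cite{Kor12,Mar18}]\label{thm:input}
Assume \eqref{eq:nongeneric}. Under $\bP(\,\cdot\mid N=n)$, as $n\to\infty$,
$$\Big(\frac{2W_{\lfloor\zeta t\rfloor}}{(\fs N)^{1/\alpha}},\ \frac{L_{\lfloor\zeta t\rfloor}}{(\fs N)^{1/2\alpha}},\ \frac{\#\{i\leq\zeta t:k_i=0\}}{N}\Big)_{t\in[0,1]}\xrightarrow{(d)}(X_t,Z_t,t)_{t\in[0,1]},$$
for the Skorokhod topology in the first coordinate and the uniform topology in the other two.
\end{theo}

We will also use that almost surely \cite[Proposition 2.10]{Kor14}:
\begin{itemize}
\item[(X1)] the local minima of $X$ in $(0,1)$ have distinct values;
\item[(X2)] if $\Delta_s>0$, then $X$ takes values below $X_s$ arbitrarily soon after $s$, and values below $X_{s-}$ arbitrarily shortly before $s$;
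\item[(X3)] if $t\in(0,1)$ is a local minimum and $t'=\sup\{s<t:X_s<X_t\}$, then $X_{t'-}<X_t$.
\end{itemize}

\subsection{Subsequential limits}

In this subsection the mobile is conditioned either on $\{N=n\}$ or on $\{n\leq N<2n\}$. Theorem \ref{thm:input} holds in both cases, the second being a mixture of the first. Given the mobile, pick independently a uniform oriented edge $e$ and a uniform vertex $v$ of $\fm$, and let $u$ be the endpoint of $e$ farther from $v$. Let $i_e$ be the corner from which $e$ is drawn, and $i_v$ the last corner of $v$. The event that $u$ or $v$ equals $v_*$ has vanishing probability, and we disregard it.

By \eqref{eq:schaeffer} and Theorem \ref{thm:input}, the functions $D_n(s,t):=(\fs N)^{-1/2\alpha}\dgr(x_{\lfloor\zeta s\rfloor},x_{\lfloor\zeta t\rfloor})$ are tight for the uniform norm, with continuous limit points. From any sequence of values of $n$ we can thus extract a subsequence along which, by Skorokhod's theorem, we may assume that the convergence of Theorem \ref{thm:input} is almost sure and that
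$$D_n\to D\ \text{ uniformly},\qquad (i_e/\zeta,\,i_v/\zeta)\to(U,V)\qquad\text{a.s.}$$
Here $D$ is a continuous pseudo-distance, and $(U,V)$ is uniform on $[0,1]^2$ and independent of $(X,Z,D)$. The rescaled maps then converge in the Gromov--Hausdorff--Prokhorov sense to $[0,1]/\{D=0\}$ with the distance $D$ and the image of Lebesgue measure. Indeed, the obvious correspondence has vanishing distortion, and the third coordinate in Theorem \ref{thm:input} couples the measures.

\begin{lem}\label{lem:ident}
Almost surely, the following holds for all $0\leq s<t\leq1$.
\begin{itemize}
\item[\rm(i)] If $x_i=x_j$ for corners such that $(i/\zeta,j/\zeta)\to(s,t)$ along a further subsequence, then $s\sim t$.
\item[\rm(ii)] If $s\sim t$, then $D(s,t)=0$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\overline W$ for the rescaled path.

(i) By \eqref{eq:same}, any limit point $a$ of $\overline W_i=\overline W_j$ lies in $\{X_{s-},X_s\}$ and in $\{X_{t-},X_t\}$, and $X\geq a$ on $(s,t)$. By (X2), if $s$ is a jump time then $a\neq X_s$, and $t$ is not a jump time. Hence $X_{s-}=X_t=\inf_{[s,t]}X$.

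(ii) Since $x_0=x_\zeta$, we may assume $0<s<t<1$. Put $a=X_t$. We first check that $t$ is not a local minimum. Otherwise the time $t'$ of (X3) satisfies $t'<s$, so that $X\geq a=X_{s-}$ on both sides of $s$. By (X2), $s$ is then a continuity point, hence a local minimum with value $a$, contradicting (X1). So $X$ takes values below $a$ arbitrarily soon after $t$. The same argument shows that $X>a$ on $(s,t)$, and by (X2) the left limits there also exceed $a$.

Choose a small $\delta>0$ such that $X$ is continuous at $s+\delta$ and $t-\delta$, and let $b:=\inf_{[s+\delta,t-\delta]}X>a$. Let $i$ be the last index before $(s+\delta)\zeta$ with $\overline W_i\leq(a+b)/2$, and let $j$ be the first index after $i$ with $W_j\leq W_i$. The increments of $W$ are at least $-1$, so $x_i=x_j$ by \eqref{eq:same}. As $X_{s-}=a$, we have $\liminf i/\zeta\geq s$, and therefore $\liminf\overline W_i\geq a$. It follows that the limit points of $j/\zeta$ lie in $[t-\delta,t]$. Thus $D$ vanishes somewhere on $[s,s+\delta]\times[t-\delta,t]$, and we let $\delta\to0$.
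\end{proof}

\begin{prop}[Bounds on $D$ and $D^*$]\label{prop:sub}
Along the subsequence above:
\begin{itemize}
\item[\rm(i)] $D\leq D^*$ almost surely;
\item[\rm(ii)] $(\fs N)^{-1/2\alpha}\dgr(u,v)\to D(U,V)$ almost surely, and $D(U,V)$ has the law of $-\min Z$;
\item[\rm(iii)] for every $K$, almost surely $D^*(U,V)\leq\liminf\,(\fs N)^{-1/2\alpha}\mathrm{d}_K(u,v)$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We have $D\leq\fz$ by \eqref{eq:schaeffer}. Now use Lemma \ref{lem:ident}(ii) and the triangle inequality.

(ii) The vertex $u$ is within distance $1$ of $x_{i_e}$, which gives the convergence. The map rooted at $e$ and pointed at $v$ has the same law as $(\fm,v_*)$. By \eqref{eq:dist}, the pair $(N,\dgr(u,v))$ thus has the law of $(N,1-\min L)$.

(iii) The vertex $u$ is that of the corner $i_e$ or of its successor. By adding two pairs and at most $1$ to the cost, we can make a chain from $u$ to $v$ start at corner $i_e$ and end at corner $i_v$. Take a further subsequence which realizes the $\liminf$ and along which the at most $2K+4$ rescaled corners converge. By Lemma \ref{lem:ident}(i) the limit is admissible in \eqref{eq:Dstar}, and the costs converge.
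\end{proof}

\section{A conditional proof of the main theorem}\label{sec:conditional}

\subsection{A solvable model and two estimates}

Let $\bq^\circ$ be the weight sequence of \cite{ABM16}, which is defined by
\begin{equation}\label{eq:special}
g_{\bq^\circ}(\alpha x)=\alpha x+(1-x)^\alpha .
\end{equation}
Its terms are non-negative, and \eqref{eq:nongeneric} holds with $z=\alpha$ and $\fs=2^\alpha$. We have $\mu(0)=1/\alpha$ and $\mu(k)\asymp k^{-1-\alpha}$ for $k\geq2$.

\begin{center}
\textit{From now on, except in Section \ref{sec:end}, the weight sequence is $\bq^\circ$.}
\end{center}

We set $\bP_n:=\bP(\,\cdot\mid n\leq N<2n)$ and, for $\eps\in(0,1)$,
$$r:=\lfloor\eps n^{1/2\alpha}\rfloor .$$
An event holds \textbf{with high probability} if its $\bP_n$-probability tends to $1$ when $n\to\infty$ and then $\eps\to0$. We write $B(x,r)$ for the set of vertices at distance at most $r$ from $x$.

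\begin{prop}[Volume of balls]\label{prop:volume}
For every $\eta>0$, with high probability, all vertices $x$ satisfy $\#B(x,2r)\leq\eps^{2\alpha-\eta}n$.
\end{prop}

Let $\gamma=(\gamma(0),\dots,\gamma(\ell))$ be a geodesic and $o$ a vertex outside $\gamma$. We say that $j$ is \textbf{accessible} from $o$ if some path from $o$ to $\gamma(j)$ has no other vertex on $\gamma$. The \textbf{boxes} are the integer intervals $[ir,(i+1)r)$, $i\geq0$. Let $A(\gamma)$ be the maximum over $o$ of the number of boxes that contain an integer accessible from $o$.

\begin{prop}[Few points of a geodesic are accessible]\label{prop:access}
There exists $\beta>0$ such that the simple geodesic $\gamma$ from the root corner satisfies $\limsup_{n}\bE_n[A(\gamma)]\leq C\eps^{-1+\beta}$ for all $\eps\in(0,1)$.
\end{prop}

\subsection{Surgery along a geodesic}

The first step is deterministic.

\begin{lem}\label{lem:surgery}
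Let $\gamma$ be a geodesic of length $\ell\geq1$ in $\fm$ which avoids $v_*$. There is a chain of cost $\ell$ from $\gamma(0)$ to $\gamma(\ell)$ all of whose corners belong to vertices $\gamma(j)$, with $j$ in a union of at most $3A(\gamma)$ boxes.
\end{lem}

\begin{proof}
The function $f(j):=\dgr(v_*,\gamma(j))$ has increments $\pm1$. Cut $[0,\ell]$ into maximal intervals on which $f$ is monotone. Consider one of them, $[a,b]$, and suppose by symmetry that $f$ decreases on it.

Given $j\in[a,b)$, follow the simple geodesic that starts with the edge of $\gamma$ from $\gamma(j)$ to $\gamma(j+1)$, up to its last vertex $\gamma(j')$ on $\gamma$. The rest of this simple geodesic shows that $j'$ is accessible from $v_*$. The piece we followed and $\gamma$ are both geodesics, so
$$f(j)-f(j')=|j'-j|=1+|j'-j-1| .$$
The second equality gives $j'>j$, and the first then gives $j'\leq b$. The two end corners of the piece form a pair of cost $j'-j$. Starting from $j=a$ and iterating, we reach $b$ with a chain of cost $b-a$. In particular $b$ is accessible.

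Concatenate these chains. Each index $j$ that was used is accessible or is a local maximum of $f$. Between two local maxima there is a local minimum, which is accessible. Hence at most $A(\gamma)+1$ boxes contain a local maximum and no accessible integer, and $2A(\gamma)+1\leq3A(\gamma)$ boxes suffice.
\end{proof}

The number of pairs in this chain may grow with $n$. We now make it bounded.

\begin{prop}[Short chains]\label{prop:chains}
For every $\delta>0$ there exists $K$ such that
$$\limsup_{n\to\infty}\bP_n\big(\mathrm{d}_K(u,v)>\dgr(u,v)+\delta n^{1/2\alpha}\big)\leq\delta .$$
\end{prop}

\begin{proof}
Put $\eta=\beta/4$. The map rooted at $e$ and pointed at $v$ is coded by a second mobile, whose law is again $\bP_n$. Let $\gamma$ be the simple geodesic from its root corner, which goes from $u$ to $v$. We make no other use of the second mobile: corners and chains refer to the first one. Cut $\{0,\dots,\zeta\}$ into $\lceil\eps^{-2\alpha-\eta}\rceil$ intervals of equal length up to rounding, called \textbf{blocks}. The following events hold with high probability.
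\begin{itemize}
\item[(a)] The geodesic $\gamma$ avoids $v_*$, and $A(\gamma)\leq\eps^{-1+\beta-\eta}$. Indeed $v_*$ is uniform given $(\fm,e,v)$ and the length of $\gamma$ is of order $n^{1/2\alpha}$. The bound comes from Proposition \ref{prop:access} and Markov's inequality.
\item[(b)] Each block contains at least $\frac12\eps^{2\alpha+\eta}n$ last corners, and $\fz_L(i,j)+2\leq r$ for $i,j$ in the same block. This follows from Theorem \ref{thm:input} and the H\"older continuity of $Z$.
\item[(c)] Each ball of radius $2r$ has at most $\eps^{2\alpha-\eta}n$ vertices, by Proposition \ref{prop:volume}.
\end{itemize}
Assume (a), (b) and (c), and take the chain $(i_h,j_h)_{h\leq p}$ of Lemma \ref{lem:surgery}. Consider one of the boxes of that lemma, and let $j_0$ be its first integer. Suppose that a block contains a corner of some $\gamma(j)$ with $j$ in this box. By (b) and \eqref{eq:schaeffer}, all the vertices of the block lie in $B(\gamma(j_0),2r)$. Distinct last corners belong to distinct vertices, so (b) and (c) leave room for at most $2\eps^{-2\eta}$ such blocks. By (a), the corners of the chain therefore meet at most
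$$K:=\lfloor6\eps^{-1+\beta-3\eta}\rfloor=\lfloor6\eps^{-1+\eta}\rfloor$$
blocks.

We now erase loops at the level of blocks. Let $h$ be the largest index such that $i_h$ is in the block of $i_1$, and replace the first $h$ pairs by the single pair $(i_1,j_h)$. Its cost is at most $\fz_L(i_h,j_h)+r$. Repeat the operation from the pair $h+1$ on, and so forth. Each block is used at most once, so
$$\mathrm{d}_K(u,v)\leq\dgr(u,v)+Kr\leq\dgr(u,v)+6\eps^{\eta}n^{1/2\alpha}.$$
It remains to fix $\eps$ small enough.
\end{proof}

\subsection{Re-rooting and conclusion}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider first a subsequential limit for the weights $\bq^\circ$ under $\bP_n$. The event $\mathrm{d}_K(u,v)\leq\dgr(u,v)+\delta n^{1/2\alpha}$ of Proposition \ref{prop:chains} occurs infinitely often with probability at least $1-\delta$. When it does, Proposition \ref{prop:sub}(ii) and (iii) give $D^*(U,V)\leq D(U,V)+\delta$. Letting $\delta\to0$ and using Proposition \ref{prop:sub}(i), we get $D^*(U,V)=D(U,V)$ almost surely. Hence
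\begin{equation}\label{eq:reroot}
D^*(U,V)\overset{(d)}{=}-\min Z .
\end{equation}
This identity concerns only $(X,Z)$ and two independent uniform variables.

Now let $\bq$ be any sequence satisfying \eqref{eq:nongeneric}, and consider any subsequential limit under $\bP(\,\cdot\mid N=n)$. By Proposition \ref{prop:sub} and \eqref{eq:reroot}, the variables $D(U,V)\leq D^*(U,V)$ have the same law, so they are almost surely equal. Thus $D=D^*$ Lebesgue-almost everywhere on $[0,1]^2$, and everywhere by continuity. All subsequential limits have the law of $(\mathcal{S}_\alpha,D^*,\mathrm{Vol})$, which proves the convergence. Finally, the subsequential limits have Hausdorff dimension $2\alpha$ almost surely by \cite{LGM11} or \cite[Theorem 1]{Mar18}.
\end{proof}

\section{The two-point function and the volume of balls}\label{sec:volume}

\subsection{Exact formulas}

By \eqref{eq:special}, the generating function of $\mu$ is $x+(1-x)^\alpha/\alpha$. Decomposing the tree coded by $W$ at its root gives
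$$\big(1-\bE[y^N]\big)^\alpha=1-y,\qquad\big(1-\bE[y^{\zeta+1}]\big)^\alpha\leq\alpha(1-y),\qquad y\in[0,1].$$
Consequently
\begin{equation}\label{eq:tails}
\bP(N=n)\asymp n^{-1-1/\alpha},\qquad\bP(\zeta\geq m)\leq Cm^{-1/\alpha}.
\end{equation}
The law of the minimal label is explicit as well. The formula below interpolates the classical one for quadrangulations \cite{BDG03}, which is the case $\alpha=2$, and we claim no novelty for it.

\begin{lem}[Two-point function]\label{lem:twopoint}
For $i\geq1$,
$$w_i:=\bP(\min L>-i)=\frac{i(i+2\alpha-1)}{(i+\alpha-1)(i+\alpha)}=1-\frac{\alpha(\alpha-1)}{(i+\alpha-1)(i+\alpha)} .$$
\end{lem}

\begin{proof}
Let $F_p$ be the total weight of the maps whose root face has degree $2p$, this face being left unweighted, and let $F_0=1$. Once pointed, such a map is coded through the BDG bijection by a closed $\pm1$ walk with $2p$ steps and one mobile for each down step. The weight of a mobile is $\alpha$ times its probability under $\bP$, and the vertices other than the pointed one are the white vertices. Dividing by the number of vertices, we find, with $N_1,\dots,N_p$ independent copies of $N$,
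$$F_p=\binom{2p}{p}\alpha^p\,\bE\Big[\frac1{1+N_1+\dots+N_p}\Big]=\binom{2p}{p}\alpha^p\int_0^1\big(1-(1-y)^{1/\alpha}\big)^p\,\mathrm{d}y=(4\alpha)^p\frac{(1/2)_p}{(\alpha+1)_p},$$
where $(a)_p=a(a+1)\cdots(a+p-1)$. On the other hand, Bouttier \& Guitter \cite{BG12} proved that
$$\sum_{p\geq0}F_px^p=1/\big(1-R_1x/(1-R_2x/(1-\cdots))\big),$$
where $R_i$ is the total weight of the mobiles whose labels are positive when the root label is shifted to $i$. Here $R_i=\alpha w_i$. Gauss's continued fraction \cite{Wal48} states that $\sum_p\frac{(a)_p}{(b)_p}x^p$ has an expansion of the same form, with coefficients
$$\frac{(a+j)(b+j-1)}{(b+2j-1)(b+2j)}\ \text{ in rank }2j+1,\qquad\frac{j(b-a+j-1)}{(b+2j-2)(b+2j-1)}\ \text{ in rank }2j .$$
For $a=1/2$ and $b=\alpha+1$, the coefficient of rank $i$ is $\frac{i(i+2\alpha-1)}{4(i+\alpha-1)(i+\alpha)}$ in both cases. Since the series determines these coefficients, the lemma follows.
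\end{proof}

\subsection{Proof of Proposition \ref{prop:volume}}

As in the corresponding continuous estimate of \cite{CMR25}, the idea is that each visit to a low label gives a chance to go much lower.

\begin{lem}\label{lem:ball}
For all integers $r\geq1$ and all $\lambda\geq C$, we have $\bP\big(\#B(v_*,r)>\lambda r^{2\alpha}\big)\leq Cr^{-2}e^{-c\lambda}$.
\end{lem}

\begin{proof}
Let $m=\lceil Mr^{2\alpha}\rceil$ and $\xi=\min(\zeta+1,m)$. Let $F$ be the event that the first $\xi$ corners all have labels larger than $-2r$. By Lemma \ref{lem:twopoint} and \eqref{eq:tails}, we can fix $M$ so large that
$$\bP(F^c)\geq\bP(\min L\leq-2r)-\bP(\zeta\geq m)\geq cr^{-2},\qquad\text{while}\qquad\bE[\xi/m]\leq Cr^{-2}.$$
Since $\xi\leq m$, there is a constant $\theta\in(0,1)$ such that
\begin{equation}\label{eq:trial}
\bE\big[e^{\theta\xi/m}\mathbf{1}_F\big]\leq1-\bP(F^c)+2\theta\,\bE[\xi/m]\leq1 .
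\end{equation}

Explore the mobile in contour order, revealing the labels around a black vertex when it is discovered. When we reach corner $i$, the corners from $i$ to the last corner of $x_i$ form a copy of the mobile which is independent of the past, with labels shifted by $L_i$.

For $j\geq0$, put $y_j=-(j-1)r$. Let $\sigma_j$ be the first corner $i\geq m$ with $L_i\leq y_j$, and $Y_j$ the number of such corners. Scan the corners from $\sigma_j$ on. Whenever the current label is at most $y_j$, perform a trial: explore the copy that starts there until it ends or $m$ of its corners have been seen, then resume the scan. The trials produce independent copies of $(\xi,F)$, and they cover all the corners counted by $Y_j$. If $\min L>y_j-2r$, then $F$ occurs in every trial. By \eqref{eq:trial}, the product of the variables $e^{\theta\xi/m}\mathbf{1}_F$ over successive trials is a supermartingale. Hence, for $\lambda>0$,
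$$\bP\big(Y_j>\lambda m,\ \min L>y_j-2r\big)\leq e^{-\theta\lambda}\,\bP(\sigma_j<\infty).$$

Let $j$ be such that $-(j+1)r<\min L\leq-jr$. Then $\min L>y_j-2r$, and $\#B(v_*,r)\leq1+m+Y_j$ by \eqref{eq:dist}. We conclude by a union bound over $j$, because
$$\sum_{j\geq0}\bP(\sigma_j<\infty)\leq2\,\bP(\zeta\geq m)+\sum_{j\geq2}\bP(\min L\leq y_j)\leq Cr^{-2}.\qedhere$$
\end{proof}

Suppose that some ball $B(x,2r)$ has more than $\eps^{2\alpha-\eta}n$ vertices. Under $\bP_n$, given $\fm$, the vertex $v_*$ falls in this ball with probability at least $\frac12\eps^{2\alpha-\eta}$, and then $B(x,2r)\subset B(v_*,4r)$. By \eqref{eq:tails} we have $\bP(n\leq N<2n)\geq cn^{-1/\alpha}$. Lemma \ref{lem:ball} thus bounds the $\bP_n$-probability that such a ball exists by $C\eps^{-2\alpha-2}\exp(-c\eps^{-\eta})$, for $\eps$ small and $n$ large. This proves Proposition \ref{prop:volume}.\qed

\section{Faces along a typical geodesic}\label{sec:pockets}

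In this section $\gamma$ is the simple geodesic from the root corner and $\ell$ is its length. Its $j$-th edge joins $\gamma(j-1)$ to $\gamma(j)$.

\subsection{Pockets and the contour walk}

A \textbf{left pocket} is a pair $a<a'$ such that the $a$-th and $a'$-th edges of $\gamma$ have the same face on their left. Right pockets are defined likewise.

\begin{lem}[Pockets shield the geodesic]\label{lem:jordan}
Let $(a,a')$ be a left pocket and $o$ a vertex outside $\gamma$. Suppose that a path from $o$ first meets $\gamma$ at $\gamma(j)$, with $a\leq j<a'$, and arrives there from the left. Then all the integers accessible from $o$ belong to $[a,a')$. The same holds on the right.
\end{lem}

\begin{proof}
Join the midpoints of the two edges by an arc inside the face that leaves both of them on the left, and close this arc along $\gamma$. We obtain a Jordan curve. Let $\Omega$ be the component of its complement that lies on the left of $\gamma$. The two remaining portions of $\gamma$ start in the other component and do not meet the curve again, so they stay there. A path of the map can only meet the curve on $\gamma$. Hence the given path lies in $\Omega$ except for its endpoint, and $o\in\Omega$. Any path from $o$ then first meets $\gamma$ on the curve.
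\end{proof}

To read the pockets off the mobile, recall from \cite{BDG04} how the faces arise. Between the corners $i$ and $i+1$, the contour turns around a black vertex. Follow the arc from $i$ to its successor, then go backwards along the simple geodesic from $i+1$. This is a stretch of the boundary of the corresponding face, made of one step down and $L_{i+1}-L_i+1$ steps up, and these stretches make up all the face boundaries. Reading the labels along them for $i=0,\dots,\zeta-1$ gives a closed $\pm1$ walk $\cC$ with $2\zeta$ steps, the \textbf{contour walk}. Each step is one side of an edge, and we say that it \textbf{belongs} to the face on that side.

The two sides of the arc from corner $i$ are the down step from $L_i$ made at this corner, and the last up step from $L_i-1$ to $L_i$ that precedes it cyclically. The down step is always on the same side of its arc, say the left. The $j$-th edge of $\gamma$ is the arc from the first corner with label $1-j$. Therefore:

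\begin{quote}
The face on the left of the $j$-th edge of $\gamma$ owns the step by which $\cC$ first reaches $-j$. The face on its right owns the step by which the time reversal of $\cC$ first reaches $-j$.
\end{quote}

Under $\bP$, the walk $\cC$ has a recursive description. It is a concatenation of face walks, one for each black child of the root. To build a face walk of half-degree $k$, take a uniform closed walk with $2k$ steps whose first step is down. These steps belong to the face. Then insert an independent copy of $\cC$ just before each of the other down steps. For the time reversal, the last step is required to be up, and a reversed copy is inserted just after each of the other up steps.

We treat the two cases together. From now on, $\cC$ denotes either the contour walk or its reversal, and ``pocket'' refers to the corresponding side. In both cases a face has one forced step and $2k-1$ \textbf{free} steps, which form a uniform path with total displacement $\pm1$. We call \textbf{loaded} the free down steps in the first case and the free up steps in the second. Each loaded step carries an independent copy of $\cC$, inserted at its upper end.

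Let $T_m$ be the hitting time of $-m$ by $\cC$. Since $\cC$ is empty with probability $1/\alpha$, and otherwise has minimum $\min L-1=-\ell$,
\begin{equation}\label{eq:hit}
\bP(T_m=\infty)=w_{m-1}\quad(m\geq1),\qquad\text{where }w_0:=1/\alpha .
\end{equation}
In particular $\bP(T_m<\infty)\leq Cm^{-2}$.

\subsection{Records on a large face}

We first consider an infinite face. Let $S$ be a simple random walk from $0$, and insert an independent copy of $\cC$ at the upper end of each down step (first case) or each up step (second case). Call $j\geq1$ a \textbf{contact} if the resulting walk first reaches $-j$ by a step of $S$. The contacts form a renewal process. The next lemma is a discrete counterpart of the records on loops studied in \cite{CMR25}.

\begin{lem}\label{lem:contact}
There is $c>0$ such that, for every $k\geq1$, the interval $[k,2k]$ contains a contact with probability at least $c$.
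\end{lem}

\begin{proof}
Let $\pi_j$ be the probability that $j$ is a contact. By \eqref{eq:hit}, it is computed as follows. Run a simple random walk from $j-1$ until it hits $-1$, give the weight $w_y$ to each loaded step with upper end $y$, and take the expected product of the weights. The part of the walk after its first visit to $0$ contributes a constant factor in $[\frac1{2\alpha},1]$. For the part before, set
$$H(y):=\prod_{i=1}^y\frac{i}{i+\alpha-1}\asymp(y+1)^{1-\alpha},\qquad y\geq0 .$$
By Lemma \ref{lem:twopoint}, for $y\geq1$,
$$\frac{w_yH(y-1)+H(y+1)}{H(y)}=\frac{y+2\alpha-1}{y+\alpha}+\frac{y+1}{y+\alpha}=2 .$$
As $H$ is bounded and $H(0)=1$, optional stopping shows that the expected product up to the first visit to $0$ is $H(j-1)$ when down steps are loaded. When up steps are loaded, each path has its weight divided by $w_1\cdots w_{j-1}$, and this product is bounded away from $0$. In both cases $\pi_j\asymp j^{1-\alpha}$.

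Let $Y$ be the number of contacts in $[k,2k]$. Then $\bE[Y]\geq ck^{2-\alpha}$. By the renewal property, and because $\alpha<2$,
$$\bE[Y^2]\leq\bE[Y]\Big(1+2\sum_{j\leq k}\pi_j\Big)\leq Ck^{2-\alpha}\,\bE[Y].$$
Hence $\bP(Y>0)\geq\bE[Y]^2/\bE[Y^2]\geq c$.
\end{proof}

Next we show that the probability to make a pocket at depth of order $k$ is comparable to the probability to reach that depth at all.

\begin{lem}\label{lem:fresh}
For all large $k$, with $\bP$-probability at least $ck^{-2}$, there is a pocket $(a,a')$ with $a\geq2k$ and $a+3k\leq a'\leq14k$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:input}, there is $M$ such that, for all large $n$ and given $N=n$, with probability at least $1/2$ we have $\max|\cC|\leq Mn^{1/2\alpha}$ and some face has half-degree at least $n^{1/\alpha}/M$. Sum over $n$ between $\frac12(k/M)^{2\alpha}$ and $(k/M)^{2\alpha}$, using \eqref{eq:tails}. We find a constant $\delta>0$ such that, with probability at least $ck^{-2}$, a face of half-degree at least $\delta k^2$ begins before $\cC$ has left $[-k,k]$.

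Condition on this event and on the past before the first such face. Its half-degree $p$ has the law $\mu$ conditioned on $[\delta k^2,\infty)$, and given $p$ its walk is a fresh face walk. Its free steps start from some level $x\in[-k-1,k]$.

Apply Lemma \ref{lem:contact} twice, using the renewal property at the first contact in $[3k,\infty)$. With probability at least $c$, the infinite face has contacts $j\in[3k,6k]$ and $j'\in[j+3k,j+6k]$. If the constant $M'\geq1+\delta$ is large enough, this remains true when we also require $S$ to hit $-12k$ within $M'k^2$ steps.

Now $p\in[M'k^2,2M'k^2]$ with probability at least $c$. For such $p$, the free steps begin with a given path of length $t\leq M'k^2$ ending at $-12k$ with probability
$$2^{-t}\,\frac{\bP(S_{2p-1-t}=12k\pm1)}{\bP(S_{2p-1}=\pm1)}\geq c\,2^{-t},$$
by the local limit theorem. So with conditional probability at least $c$, our face has two contacts $j,j'$ as above. Before the free steps began, $\cC$ stayed above $-2k$. Therefore $(j-x,j'-x)$ is a pocket of the required kind.
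\end{proof}

\subsection{Pockets at every place and scale}

Let $\cF_m$ be generated by the steps of $\cC$ up to time $T_m$ and by their partition into faces. For $m,k\geq1$, let $\cH(m,k)$ be the event that
\begin{center}
$T_{m+15k}=\infty$, \ or there is a pocket $(a,a')$ with $m\leq a$ and $a+3k\leq a'\leq m+15k$.
\end{center}
This event belongs to $\cF_{m+15k}$.

\begin{prop}\label{prop:band}
There is $p_0>0$ such that $\bP(\cH(m,k)\mid\cF_m)\geq p_0$ for all $m\geq1$ and all large $k$, uniformly in $m$.
\end{prop}

The faces in progress at time $T_m$ can be arbitrary. The point is that they must all climb back to level $-m$ or above. They are thus unlikely to descend by $k$ in fewer than $\delta k^2$ steps, and about half of these steps carry a fresh copy of $\cC$.

\begin{proof}
We work given $\cF_m$ on the event $\{T_m<\infty\}$, since there is nothing to prove otherwise. Delete from $\cC$ all the copies inserted at a level $\leq-m$. Call the remaining walk $\widehat\cC$, and call \textbf{sites} its loaded steps with upper end $\leq-m$. Nothing is deleted before $T_m$. Given $\widehat\cC$ and its faces, the walks carried by the sites are independent copies of $\cC$.

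Every face of $\widehat\cC$ begins and ends at a level $>-m$. When $\widehat\cC$ is at a level $x\leq-m$, it is therefore in the middle of a face. Given the past and the degree of this face, its remaining free steps form a uniform path ending at a level $\geq-m\geq x$, and if none remains the next step is a forced up step. So the next step is up with conditional probability at least $1/2$. It follows that
$$\big((-m-\widehat\cC_t)_+\big)^2-Y_t,\qquad t\geq T_m,$$
is a supermartingale started from $0$, where $Y_t$ counts the steps up to time $t$ whose upper end is $\leq-m$.

Let $\nu=\lfloor\delta k^2\rfloor$. Stop $\widehat\cC$ when it reaches $-m-k$, completes its $\nu$-th site, or ends. Among the steps counted by $Y$, the down steps outnumber the up steps by between $0$ and $k$, and the steps of one of these two kinds are exactly the sites. Thus $Y\leq2\nu+k$ at the stopping time, and
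\begin{equation}\label{eq:steep}
\bP\big(\widehat\cC\text{ is stopped at }-m-k\mid\cF_m\big)\leq\frac{2\nu+k}{k^2}.
\end{equation}
Call a site \textbf{deep} if its copy goes down by $k$, which has probability $h:=\bP(T_k<\infty)\leq Ck^{-2}$. Fix $\delta>0$ so small that both $\nu h$ and the right side of \eqref{eq:steep} are at most $1/4$ for large $k$. Let $E$ be the event that $\widehat\cC$ completes its $\nu$-th site without having reached $-m-k$. We distinguish two cases.

\textsc{Case 1:} $\bP(E\mid\cF_m)\leq1/4$. If $\cC$ reaches $-m-2k$, then $E$ occurs, or $\widehat\cC$ is stopped at $-m-k$, or one of the first $\nu$ sites is deep. Each of these events has conditional probability at most $1/4$. Hence $T_{m+2k}=\infty$ with conditional probability at least $1/4$, and this implies $\cH(m,k)$.

\textsc{Case 2:} $\bP(E\mid\cF_m)>1/4$. Condition further on $\widehat\cC$ and its faces, on the event $E$. Consider the event that the first deep site is among the first $\nu$ sites and that its copy has a pocket $(a,a')$ as in Lemma \ref{lem:fresh}. A copy with such a pocket is deep, so this event has probability at least
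$$\sum_{i=1}^{\nu}(1-h)^{i-1}ck^{-2}\geq\tfrac34\,c\,\nu k^{-2},$$
which is bounded away from $0$. When it occurs, the copy is inserted at a level $x\in(-m-k,-m]$, and $\cC$ has stayed strictly above $-m-2k$ before it. As $x-a\leq-m-2k$, the pair $(a-x,a'-x)$ is a pocket of $\cC$. It satisfies $a-x\geq m$ and $a'-x\leq m+15k$, so $\cH(m,k)$ occurs.
\end{proof}

\subsection{Proof of Proposition \ref{prop:access}}

Let $Q=30^J$, for an integer $J\geq1$ to be chosen in terms of $\eps$, and let $R=Qr$. We take $n$ so large that Proposition \ref{prop:band} applies for all $k\geq r$. On a given side of $\gamma$, call an integer $j$ \textbf{covered} if $j>\ell$, or if $a\leq j<a'$ for a pocket $(a,a')$ of that side with $a'-a\leq R$. Call a box \textbf{exposed} if it contains an integer that is not covered.

\paragraph{Porosity.}
Fix $i\geq1$ and let $I_0=[iR,(i+1)R)$. Cut $I_0$ into $30$ equal intervals, choose one of them, $I_1$, uniformly and independently of the mobile, and iterate. We obtain $I_0\supset I_1\supset\dots\supset I_J$, where $I_J$ is a uniform box of $I_0$. For $j<J$, write $I_j=[m_j,m_j+30k_j)$ and $\cH_j=\cH(m_j,k_j)$. Let $Y$ be the number of events $\cH_j$ that occur, and put $\theta=29/30$. We bound $Y$ in two ways.

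First fix the mobile. If $\cH_j$ occurs, one of the $30$ subintervals of $I_j$ consists of covered integers, and $I_{j+1}$ is this subinterval with probability $1/30$. If $I_J$ is exposed, this never happened. Choosing the intervals one at a time, we get
\begin{equation}\label{eq:por1}
\bE\big[\mathbf{1}_{\{I_J\text{ exposed}\}}\,\theta^{-Y}\ \big|\ \text{mobile}\big]\leq1 .
\end{equation}

Now fix the intervals instead, and keep only the indices $j$ for which $I_{j+1}$ lies in the second half of $I_j$. Let $G$ be their number. For such $j$ we have $m_{j+1}\geq m_j+15k_j$, so $\cH_j\in\cF_{m_{j'}}$ for all $j'>j$. Successive applications of Proposition \ref{prop:band} bound the conditional expectation of $\theta^Y$ given $\cF_{iR}$ by $(1-p_0/30)^G$. Since $G$ is binomial with parameters $(J,1/2)$,
\begin{equation}\label{eq:por2}
\bE\big[\theta^{Y}\mid\cF_{iR}\big]\leq(1-p_0/60)^J=Q^{-2\kappa}
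\end{equation}
for a constant $\kappa>0$.

By \eqref{eq:por1}, \eqref{eq:por2} and the Cauchy--Schwarz inequality, $\bP(I_J\text{ exposed}\mid\cF_{iR})\leq Q^{-\kappa}$. If $T_{iR}=\infty$, no box of $I_0$ is exposed. Using \eqref{eq:hit}, the expected number under $\bP$ of exposed boxes in $[R,\infty)$ is thus at most
$$\sum_{i\geq1}\bP(T_{iR}<\infty)\,Q^{1-\kappa}\leq CR^{-2}Q^{1-\kappa}.$$
Dividing by $\bP(n\leq N<2n)\geq cn^{-1/\alpha}$, we see that under $\bP_n$ it is at most $C\eps^{-2}Q^{-1-\kappa}$, for each of the two sides.

\paragraph{Counting accessible points.}
Let $o$ be a vertex outside $\gamma$. Suppose first that some accessible integer $j\in(0,\ell)$ is covered on the side from which it is reached. By Lemma \ref{lem:jordan}, all accessible integers then lie in an interval of length at most $R$, which meets at most $Q+1$ boxes. Otherwise, every accessible integer lies in $[0,R)$, or equals $\ell$, or lies in a box of $[R,\infty)$ which is exposed on one side. The resulting bound does not depend on $o$, and so
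$$\bE_n[A(\gamma)]\leq Q+1+C\eps^{-2}Q^{-1-\kappa}.$$
Choose $J$ such that $\eps^{-2/(2+\kappa)}\leq Q<30\,\eps^{-2/(2+\kappa)}$. The right side is then at most $C\eps^{-1+\beta}$ with $\beta=\kappa/(2+\kappa)$. This proves Proposition \ref{prop:access}, and completes the proof of Theorem \ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{ABM16} J.~Ambj\o rn, T.~Budd and Y.~Makeenko. Generalized multicritical one-matrix models. \emph{Nuclear Phys. B}, 913:357--380, 2016.

\bibitem{BDG03} J.~Bouttier, P.~Di~Francesco and E.~Guitter. Geodesic distance in planar graphs. \emph{Nuclear Phys. B}, 663:535--567, 2003.

\bibitem{BDG04} J.~Bouttier, P.~Di~Francesco and E.~Guitter. Planar maps as labeled mobiles. \emph{Electron. J. Combin.}, 11:R69, 2004.

\bibitem{BG12} J.~Bouttier and E.~Guitter. Planar maps and continued fractions. \emph{Comm. Math. Phys.}, 309:623--662, 2012.

\bibitem{Cur23} N.~Curien. \emph{Peeling Random Planar Maps}. Lecture Notes in Mathematics 2335, Springer, 2023.

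\bibitem{CMR25} N.~Curien, G.~Miermont and A.~Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566, 2025.

\bibitem{JS15} S.~Janson and S.~\"O.~Stef\'ansson. Scaling limits of random planar maps with a unique large face. \emph{Ann. Probab.}, 43:1045--1081, 2015.

\bibitem{Kor12} I.~Kortchemski. Invariance principles for Galton--Watson trees conditioned on the number of leaves. \emph{Stochastic Process. Appl.}, 122:3126--3172, 2012.

\bibitem{Kor14} I.~Kortchemski. Random stable laminations of the disk. \emph{Ann. Probab.}, 42:725--759, 2014.

\bibitem{KR97} P.~Koskela and S.~Rohde. Hausdorff dimension and mean porosity. \emph{Math. Ann.}, 309:593--609, 1997.

\bibitem{LG13} J.-F.~Le~Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.}, 41:2880--2960, 2013.

\bibitem{LGM11} J.-F.~Le~Gall and G.~Miermont. Scaling limits of random planar maps with large faces. \emph{Ann. Probab.}, 39:1--69, 2011.

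\bibitem{MM07} J.-F.~Marckert and G.~Miermont. Invariance principles for random bipartite planar maps. \emph{Ann. Probab.}, 35:1642--1705, 2007.

\bibitem{Mar18} C.~Marzouk. On scaling limits of planar maps with stable face-degrees. \emph{ALEA}, 15:1089--1122, 2018.

\bibitem{Mie13} G.~Miermont. The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.}, 210:319--401, 2013.

\bibitem{Wal48} H.~S.~Wall. \emph{Analytic Theory of Continued Fractions}. Van Nostrand, New York, 1948.

\end{thebibliography}
\end{document}
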